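\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Type B corrections and the mutual information of spiked orthogonally invariant matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the replica formula for the mutual information in the rank one spiked matrix model with noise density proportional to $\exp(-\frac N2\Tr V)$. It holds for every confining polynomial $V$ and every signal strength. The noise enters through the same function that governs the type B correction to the spectrum. The argument also proves the replica formula for linear regression with an orthogonally invariant design.
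\end{abstract}
\maketitle

\section{Introduction}

Free probability describes in detail what a perturbation of rank one does to the spectrum of a large invariant random matrix. The following example will occupy us. Let $Z$ be a real symmetric $N\times N$ matrix with density proportional to $\exp(-\frac N2\Tr V(Z))$ and limiting spectral measure $\rho$. Let $X\in\mathbb R^N$ have independent entries with a law $\pi$ of second moment one, and put
\begin{equation}\label{eq:model}
Y=\frac\theta N XX^T+Z,\qquad \theta>0.
\end{equation}
If $G$ is the Cauchy transform of $\rho$, the outliers created by the perturbation sit at the real zeros of $1-\theta G$ \cite{BGN}. Shlyakhtenko \cite{S} explained such results, for unitarily invariant and Gaussian matrices, by asymptotic freeness of type B in the sense of \cite{BS}. The perturbation adds a term $\eta'/N$ to the empirical spectral measure, and the Cauchy transform of $\eta'$ is $\partial_z\log(1-\theta G(z))$.

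The spectrum does not tell us how much can be learned about $X$, since an estimator may also exploit $\pi$. This is measured by the mutual information $I(X;Y)$. Write $i(s)=I(X_1;\sqrt sX_1+g)$, with $g$ a standard Gaussian. For Gaussian noise the answer is known.

\begin{theorem*}\cite{BDM,LM}
If $V(\lambda)=\lambda^2/2$, then
$$\frac1N I(X;Y)\to\min_{0\le m\le1}\Big\{i\big(\theta^2(1-m)\big)+\frac{\theta^2m^2}4\Big\}.$$
\end{theorem*}

For other potentials the entries of $Z$ are dependent, and Gaussian interpolation does not apply. Barbier, Camilli, Mondelli and S\'aenz \cite{BCMS} used the non-rigorous replica method to predict the limit for polynomials of low degree. Barbier, Camilli, Xu and Mondelli \cite{BCXM} extended the prediction to general $V$. Dudeja, Liu and Ma \cite{DLM} found the best performance within a large class of iterative algorithms, and their fixed point equations match the replica equations. To our knowledge the prediction has not been proved for non-quadratic $V$. An older conjecture of the same kind concerns regression with an orthogonally invariant design \cite{TUK,TCVS}. It was proved for certain products of matrices in \cite{BMMK}, and under a high temperature condition in \cite{LFSW}.

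We prove both formulas, with no condition on the signal strength. For a positive random variable $\varphi$ put
\begin{equation}\label{eq:J}
J(\varphi)=\inf_{0<m\le1}\ \sup_{s,\gamma\ge0}\Big\{i(s)+\frac12\E\log(\varphi+\gamma)-\frac{(s+\gamma)m}2+\frac{1-m+\log m}2\Big\}.
\end{equation}
Our main result, Theorem~\ref{thm:main}, says that
$$\frac1NI(X;Y)\to J(\varphi),\qquad \varphi=|1-\theta G(\lambda+i0)|^2,\quad\lambda\sim\rho .$$
The stationary points of the expression in \eqref{eq:J} solve
$$m=2i'(s)=\E\frac1{\varphi+\gamma},\qquad 1+s+\gamma=\frac1m .$$
After a change of variables these are the equations of \cite{BCXM,DLM}, and \eqref{eq:J} decides between their solutions. We also obtain the minimal mean square error in the presence of arbitrarily weak side information. Without side information we bound the performance of every estimator, but we do not prove that the bound is attained.

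Our starting point is the idea of \cite{S} that a finite rank perturbation should be studied through the $1/N$ correction it produces. Up to a constant, the log-likelihood of a candidate unit vector $v$ is
$$-\frac N2\big(\Tr V(Y-\theta vv^T)-\Tr V(Y)\big).$$
The bracket is the integral of $V$ against such a correction, so the correction determines the information at leading order. As in \cite{S}, it is a function of one Cauchy transform, here that of the spectral measure of $Y$ at $v$. Thus $Y$ reveals essentially nothing beyond the way the signal is distributed among its spectral subspaces. The argument of $1-\theta G$ gives the correction computed in \cite{S}, and its modulus gives this distribution.

We show that all invariant observations of this kind with the same distribution carry the same information, whatever $\pi$ is. This makes rigorous the passage to a quadratic surrogate Hamiltonian proposed in \cite{BCXM}. It also lets us deform the observation into a scalar Gaussian channel. Along the deformation the errors in different subspaces obey a subordination relation, familiar from the adaptive TAP approach \cite{OW}. We treat that relation as a Hamilton--Jacobi equation with a unique concave solution, following the point of view of \cite{Mo,CMX}. Concentration of overlaps is obtained from Gaussian side information, as in \cite{BM}.

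Section 2 introduces invariant observations and gives a criterion for two of them to carry the same information. Section 3 computes that information and proves the main theorem. Section 4 works out examples and treats regression.

\section{Invariant observations.}

Throughout, $\pi$ has finite moments of all orders and second moment one. Let $\Sph$ be the sphere of radius $\sqrt N$ in $\mathbb R^N$ and $\sigma$ its uniform measure. Put $x=\sqrt NX/|X|$, with $x=(1,\dots,1)$ if $X=0$, and let $\pi_N$ be the law of $x$. The letter $w$ denotes an independent standard Gaussian vector.

We use two standard facts. First, the signal and independent samples from its posterior law are exchangeable given the observations (the Nishimori identity). Second, suppose that an observation $W$ determines mutually orthogonal projections $P_k$. Let $z=\sum_k\sqrt{t_k}P_kx+w$, and let $C$ be the covariance of $x$ given $(W,z)$. Then \cite{GSV,PP}
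\begin{equation}\label{eq:immse}
\partial_{t_k}I(x;W,z)=\tfrac12\E\Tr P_kC,\qquad
\partial_{t_k}\partial_{t_l}I(x;W,z)=-\tfrac12\E\Tr P_kCP_lC .
\end{equation}
In particular the information is nondecreasing and concave in $t$. The same holds for $X$, and $2i'(s)\le1/(1+s)$ by comparison with the best linear estimator.

The next lemma, a variant of an estimate in \cite{PW}, allows us to replace $X$ by $x$.

\begin{lemma}\label{lem:norm}
Let $W$ be independent of $X$ with density $e^\ell$, where $\ell$ is $C^1$ and bounded above, and $\nabla\ell$ has polynomial growth. Let $M_0,M_1$ be functions of $X$, and assume that $W,M_0,M_1$ have all moments. Then for any pair of dual norms,
$$|I(X;M_0+W)-I(X;M_1+W)|\le2\,(\E\|\nabla\ell(W)\|_*^2)^{1/2}(\E\|M_1-M_0\|^2)^{1/2}.$$
\end{lemma}

\begin{proof}
Put $M_s=(1-s)M_0+sM_1$, and let a prime denote an independent copy of $X$. Then
$$I(X;M_s+W)=\E\ell(W)-\E\log\E'e^{\ell(W+M_s-M_s')}.$$
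The derivative in $s$ is $-\E\ip{\nabla\ell(W')}{\dot M-\dot M'}$, where $X'$ is now a posterior sample and $W'=W+M_s-M_s'$. By the Nishimori identity $(W',\dot M')$ has the law of $(W,\dot M)$. Apply the Cauchy--Schwarz inequality.
\end{proof}

Since $\E|X-x|^2=o(N)$, the lemma gives $I(x;\sqrt hx+w)=Ni(h)+o(N)$.

\subsection{Definition of a profile}
An \emph{invariant observation} $Y$ is given by a Markov kernel $x\mapsto Q_x$ from $\Sph$ to a standard Borel $O(N)$-space, such that $Q_{Rx}=R_*Q_x$ for all $R\in O(N)$. We write $I_\pi(Y)$ and $I_\sigma(Y)$ for $I(x;Y)$ when $x$ has law $\pi_N$ and $\sigma$, respectively. If $Q=\int Q_x\,d\sigma$, then $\KL(Q_x\|Q)$ does not depend on $x$. Hence it equals $I_\sigma(Y)$, and $I_\pi(Y)\le I_\sigma(Y)$.

Fix $\alpha_1,\dots,\alpha_K>0$ with sum one, and let
$$\Omega=\Big\{\varphi\in(0,\infty)^K:\sum_k\alpha_k/\varphi_k\le1\Big\}.$$
We identify $\varphi\in\Omega$ with the random variable equal to $\varphi_k$ with probability $\alpha_k$. A sequence of invariant observations has \emph{profile} $\varphi$ if there are mutually orthogonal projections $P_1,\dots,P_K$, equivariant functions of $Y$, such that in probability
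$$\frac{\operatorname{rank}P_k}N\to\alpha_k,\qquad\frac{|P_kx|^2}N\to\frac{\alpha_k}{\varphi_k}.$$
By invariance this condition does not involve the law of $x$. The projection $P_*=1-\sum P_k$ has rank $o(N)$, but it may carry a macroscopic part of $x$. The \emph{excess} of $Y$ is
$$\varepsilon(Y)=\limsup_N\frac1NI_\sigma(Y)-\frac12\E\log\varphi .$$

Suppose that some projections have ranks $n_k\ge1$ and sum to the identity. Under $\sigma$ the energies $e_k=|P_kx|^2/N$ have a Dirichlet law. By Stirling's formula its density on the simplex is
\begin{equation}\label{eq:dir}
N^{O(1)}\prod_ke_k^{-1}(Ne_k/n_k)^{n_k/2}.
\end{equation}
The function $\sum_k(\alpha_k\log(e_k/\alpha_k)-\varphi_ke_k)$ has its unique maximum at $e_k=\alpha_k/\varphi_k$. So if $n_k/N\to\alpha_k$ and $\varphi\in\Omega$, Laplace's method gives
\begin{equation}\label{eq:laplace}
\frac1N\log\int e^{-\frac12\sum_k\varphi_k|P_kx|^2}d\sigma\to-\frac12-\frac12\E\log\varphi,
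\end{equation}
provided that either $P_*\ne0$ or $\sum\alpha_k/\varphi_k=1$.

\begin{example}\label{ex:frame}
Let $\sum\alpha_k/\varphi^0_k=1$. Let $\Pi_k$ be coordinate projections with sum $1$ and ranks $n_k\sim\alpha_kN$, and write $u_k=\Pi_ku$. Given $x$, draw $O\in O(N)$ with density proportional to $\exp(-\frac12\sum_k\varphi_k^0|(O^Tx)_k|^2)$ with respect to Haar measure. By \eqref{eq:dir} and \eqref{eq:laplace}, the observation $O$ has profile $\varphi^0$ and excess $0$, with $P_k=O\Pi_kO^T$.
\end{example}

\begin{lemma}\label{lem:add}
Let $Y$ have profile $\varphi$. Let $T=\sum t_kP_k+t_*P_*$ with $t_k,t_*\ge0$, and $z=T^{1/2}x+w$. Then $(Y,z)$ has profile $\varphi+t$ and excess at most $\varepsilon(Y)$.
\end{lemma}

\begin{proof}
Remove from $P_k$ the line spanned by $P_kz$. The new energy of $x$ is
$$\frac1N\Big(|P_kx|^2-\frac{\ip x{P_kz}^2}{|P_kz|^2}\Big)\to\alpha_k\Big(\frac1{\varphi_k}-\frac{t_k/\varphi_k^2}{1+t_k/\varphi_k}\Big)=\frac{\alpha_k}{\varphi_k+t_k}.$$
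For $\Sigma=\sum(1+t_k/\varphi_k)P_k+LP_*$ we have
$$\frac1NI(x;z\,|\,Y)\le\frac1N\E\KL\big(\mathcal N(T^{1/2}x,1)\,\|\,\mathcal N(0,\Sigma)\big)\le\frac12\sum_k\alpha_k\log\Big(1+\frac{t_k}{\varphi_k}\Big)+\frac{t_*}{2L}+o(1).$$
Let $L\to\infty$.
\end{proof}

\subsection{A criterion for equality of informations}
The first lemma shows that the error made by using a wrong likelihood is largest for the uniform prior.

\begin{lemma}\label{lem:KL}
Let $Y$ be invariant with $I_\sigma(Y)<\infty$, and let $H(x,Y)$ be bounded and invariant under $O(N)$. Put
$$\mathcal G_\pi=\E\Big[H(x,Y)-\log\int e^{H(x',Y)}\pi_N(dx')\Big],$$
and define $\mathcal G_\sigma$ in the same way. Then $0\le I_\pi(Y)-\mathcal G_\pi\le I_\sigma(Y)-\mathcal G_\sigma$.
\end{lemma}

\begin{proof}
Subtract a function of $Y$ from $H$ so that $\int e^{H(x,Y)}\sigma(dx)=1$. The function $x\mapsto\int e^{H(x,\cdot)}dQ$ is invariant and has mean one, so it equals one. Thus $Q'_x=e^{H(x,\cdot)}Q$ is a Markov kernel, and $\KL(Q_x\|Q'_x)=I_\sigma-\mathcal G_\sigma$ for every $x$.

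This number is therefore the relative entropy of the two joint laws obtained from the prior $\pi_N$. By the chain rule it dominates the mean relative entropy of the two posteriors. The posterior for $Q'$ is proportional to $e^H\pi_N$, so that mean equals $I_\pi-\mathcal G_\pi$.
\end{proof}

For a symmetric matrix $A$ and a vector $y$ put
$$f(A,y)=\frac1N\log\int e^{-\frac12\ip{x'}{Ax'}+\ip y{x'}}\pi_N(dx').$$
Clearly
\begin{equation}\label{eq:lip}
|f(A,y)-f(A',y')|\le\tfrac12\|A-A'\|+|y-y'|/\sqrt N .
\end{equation}

\begin{lemma}\label{lem:conc}
Let $A=\sum a_k\Pi_k$, where the $a_k$ are finitely many constants and the $\Pi_k$ are coordinate projections of rank at least $2$ with sum $1$. Let $(u,y)\in\Sph\times\mathbb R^N$ be independent of $x\sim\pi_N$, with $\E|y|^2=O(N)$. Assume that the Gram matrices of the pairs $(u_k,y_k)/\sqrt N$ converge in probability to constants. Given $(x,u,y)$, let $O$ be uniform on $\{O:Ou=x\}$.

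Then $f(OAO^T,Oy)-\E f(OAO^T,Oy)\to0$ in probability. Up to $o(1)$, the expectation depends on the law of $(u,y)$ only through the limiting Gram matrices.
\end{lemma}

\begin{proof}
Let $\bar f(x,u,y)$ be the average over $O$. By \eqref{eq:lip}, the function $O\mapsto f(OAO^T,Oy)$ is Lipschitz for the Hilbert--Schmidt norm, with constant $\|A\|+|y|/\sqrt N$. An $L$-Lipschitz function on $SO(n)$ has variance $O(L^2/n)$ \cite[Theorem 5.17]{Me}. The two components of $\{Ou=x\}$ give the same law, because some reflection commutes with $A$ and fixes $u$ and $y$. Hence $f-\bar f\to0$ in probability.

Two points $a,b\in\Sph$ are related by a rotation $R$ with $\|R-1\|=|a-b|/\sqrt N$. So \eqref{eq:lip} shows that $\bar f$ is Lipschitz in $(x,u,y)/\sqrt N$ on bounded sets. It is unchanged when the coordinates of $x$ are permuted, since $\pi_N$ is exchangeable. It is also unchanged when a block diagonal orthogonal matrix is applied to $(u,y)$.

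Now take independent triples $(x,u,y)$ and $(x',u',y')$ with the same limiting Gram matrices. The empirical laws of the coordinates of $x$ and $x'$ tend to $\pi$ in the quadratic Wasserstein distance. After a permutation we therefore have $|x-x'|=o(\sqrt N)$ in probability. By polar decomposition in each block, a block diagonal orthogonal matrix brings $(u,y)$ within $o(\sqrt N)$ of $(u',y')$. The two values of $\bar f$ thus differ by $o(1)$ in probability. Both claims follow, since $|f|\le\frac12\|A\|+|y|/\sqrt N$ is uniformly integrable.
\end{proof}

\begin{proposition}\label{prop:compare}
If $Y$ and $Y'$ have the same profile, then
$$\limsup_N\frac1N|I_\pi(Y)-I_\pi(Y')|\le\max(\varepsilon(Y),\varepsilon(Y')).$$
\end{proposition}

\begin{proof}
Choose integers $n_k\sim\alpha_kN$ with $\sum n_k\le N-2$ such that, for both observations, $\operatorname{rank}P_k\ge n_k$ with probability tending to one. Replace $P_k$ by a uniformly random subprojection of rank $n_k$. On the exceptional event use a uniformly random orthogonal family with these ranks. Recording these choices changes neither the informations nor the limiting energies.

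Apply Lemma~\ref{lem:KL} with $H=-\frac12\sum\varphi_k|P_kx|^2$. Since $\E H/N\to-\frac12$, formula \eqref{eq:laplace} gives $\mathcal G_\sigma/N\to\frac12\E\log\varphi$. Therefore
$$o(1)\le\frac1NI_\pi(Y)+\frac12+\E f\Big(\sum\varphi_kP_k,0\Big)\le\varepsilon(Y)+o(1).$$
Let $\Pi_k$ be coordinate projections of ranks $n_k$. Choose $O$ uniformly subject to $O\Pi_kO^T=P_k$ for all $k$, and put $u=O^Tx$. By invariance $u$ is independent of $x$, and $O$ is uniform on $\{Ou=x\}$ given $(x,u)$. Lemma~\ref{lem:conc}, with $y=0$, shows that the term $\E f$ is the same for $Y$ and $Y'$ up to $o(1)$.
\end{proof}

\section{The replica formula.}

We first compute the information for the frames of Example~\ref{ex:frame}, which by Proposition~\ref{prop:compare} settles every profile. We then find the profile of a spiked matrix. The main result is stated in \S\ref{sec:main}.

It is convenient to write $J(\varphi)=\inf_{0<m\le1}(\Psi_m(\varphi)+\kappa(m))$, where
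$$\Psi_m(\varphi)=\frac12\sup_{\gamma\ge0}\{\E\log(\varphi+\gamma)-\gamma m\},\qquad
\kappa(m)=\sup_{s\ge0}\Big\{i(s)-\frac{sm}2\Big\}+\frac{1-m+\log m}2 .$$
Adding $\gamma\ge0$ to two numbers brings their logarithms closer. Hence
\begin{equation}\label{eq:Jlip}
|J(\varphi)-J(\varphi')|\le\tfrac12\E|\log\varphi-\log\varphi'|.
\end{equation}

\begin{lemma}\label{lem:R}
Let $\varphi>0$ be bounded with $\E(1/\varphi)\le1$, and let $R$ be the $R$-transform of the law of $\varphi-1$. Then
$$J(\varphi)=\inf_{0<m\le\E(1/\varphi)}\ \sup_{s\ge0}\Big\{i(s)-\frac{sm}2+\frac12\int_0^mR(-a)\,da\Big\}.$$
In particular $J(1+h)=i(h)$ for $h\ge0$.
\end{lemma}

\begin{proof}
The supremum in $\kappa$ is attained at some $s\le1/m-1$, so $\kappa$ is nondecreasing. For $m\ge\E(1/\varphi)$ the optimal $\gamma$ is $0$ and $\Psi_m$ is constant. We may thus assume $m\le\E(1/\varphi)$.

The optimal $\gamma$ then solves $\E(\varphi+\gamma)^{-1}=m$, which means that $R(-m)=1/m-1-\gamma$. So $\Psi_m+\frac12(1-m+\log m)$ has derivative $\frac12R(-m)$ in $m$, and it tends to $0$ as $m\to0$. This proves the formula. For $\varphi=1+h$ we have $R=h$, and the last claim follows from the concavity of $i$ and the bound $2i'(h)\le1/(1+h)$.
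\end{proof}

\subsection{Frames with Gaussian side information}
Let $O$ be as in Example~\ref{ex:frame}, and put $u=O^Tx$ and $z=\sum\sqrt{t_k}u_k+w$. By Lemma~\ref{lem:add}, $(O,z)$ has profile $\varphi^0+t$ and excess at most $0$. By \eqref{eq:immse}, the functions $t\mapsto I_\pi(O,z)/N$ are concave and uniformly Lipschitz.

Fix a countable dense set of base points $\varphi^0$ containing $(1,\dots,1)$. Every sequence of dimensions has a subsequence along which these functions converge for all the chosen base points. By Proposition~\ref{prop:compare} the limit depends only on $\varphi^0+t$. The open orthants $\varphi^0+(0,\infty)^K$ cover the interior $\Omega^\circ$ of the convex set $\Omega$. We thus obtain a concave function $\mathcal I$ on $\Omega^\circ$, and
\begin{equation}\label{eq:diag}
\mathcal I(1+h,\dots,1+h)=i(h),\qquad h>0.
\end{equation}
For $\gamma\in[0,\infty]$ define the vector
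$$c_\varphi(\gamma)=\Big(\frac{\alpha_k}{2(\varphi_k+\gamma)}\Big)_{k=1}^K .$$

\begin{lemma}\label{lem:sub}
If $\mathcal I$ is differentiable at $\varphi\in\Omega^\circ$, then $\nabla\mathcal I(\varphi)=c_\varphi(\gamma)$ for some $\gamma\in[0,\infty]$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi^0+t$ with all $t_k>0$, and define $m_k$ by $\partial_k\mathcal I(\varphi)=\alpha_km_k/2$. Gradients of concave functions converge where the limit is differentiable. So by \eqref{eq:immse}, $\alpha_km_k$ is the limit of the minimal mean square error for $u_k$, divided by $N$. Comparison with the estimator $\sqrt{t_k}z_k/\varphi_k$ gives $0\le m_k\le1/\varphi_k$.

The posterior is $e^{H(O^Tx')}\pi_N(dx')/\mathcal Z$, where
$$H(u')=-\frac12\sum_k\varphi_k|u'_k|^2+\ip y{u'},\qquad y=\sum_k\sqrt{t_k}z_k .$$
Put $u^1=u$, and let $u^2,u^3$ be the images under $O^T$ of two posterior samples. We first show that their overlaps concentrate.

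Let $F_N=N^{-1}\log\mathcal Z$. Since $I_\pi(O,z)=\E H(u)-N\E F_N$, Lemma~\ref{lem:conc} shows that for each $t$, in probability,
$$F_N\to F=-\frac12+\frac12\sum_k\frac{\alpha_kt_k}{\varphi^0_k}-\mathcal I(\varphi^0+t).$$
Fix $k$ and vary $\tau=\sqrt{t_k}$, keeping $(x,O,w)$ and the other $t_l$ fixed. Then $H(u')$ is a quadratic polynomial in $\tau$. Its leading coefficient is at least $-2N$, and
$$L(u'):=\frac1N\partial_\tau H(u')=\frac\tau N\ip{u_k}{u'_k}+\frac1N\ip{z_k-\tau u'_k}{u'_k}.$$
For small $\eta$ of either sign, the posterior mean of $e^{\eta NL}$ is therefore at most
$$\exp\big(N(F_N(\tau+\eta)-F_N(\tau)+2\eta^2)\big).$$
As $F$ is differentiable at $\tau$, Markov's inequality shows that in probability
$$L(u^2)\to\partial_\tau F=\tau\alpha_k(1/\varphi_k^0-m_k).$$
By the Nishimori identity, the last term of $L(u^2)$ has the law of $\ip{w_k}{u_k}/N$, which tends to $0$. Using exchangeability again we obtain, in probability and for $j\ne j'$,
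\begin{equation}\label{eq:overlap}
\frac{|u^j_k|^2}{n_k}\to\frac1{\varphi^0_k},\qquad
\frac{\ip{u^j_k}{u^{j'}_k}}{n_k}\to\frac1{\varphi^0_k}-m_k,\qquad
\frac{\ip{y_k}{u^j_k}}{n_k}\to\frac{t_k}{\varphi^0_k}.
\end{equation}

We now integrate by parts on $O(N)$. Let $a$ and $b$ be indices in blocks $k\ne l$. Let $D$ be the derivative along the right translations of $O$ for which $Du_a=u_b$ and $Du_b=-u_a$, with $z$ held fixed. Then
$$DH(u)=(\varphi_l-\varphi_k)u_au_b+y_au_b-y_bu_a .$$
Given $z$, the signal, the first sample and $O$ have joint density proportional to $e^{H(u^1)+H(u^2)}/\mathcal Z$ with respect to $\pi_N\otimes\pi_N\otimes\text{Haar}$. Also $D\log\mathcal Z$ is the posterior mean of $DH$. With $d=u^1-u^2$, invariance of Haar measure gives
$$\E\Big[d_b^2-d_a^2+d_ad_b\big(DH(u^1)+DH(u^2)-DH(u^3)\big)\Big]=0 .$$
Average this over $a$ and $b$. By \eqref{eq:overlap}, $\ip{d_k}{u^j_k}/n_k$ tends to $m_k,-m_k,0$ for $j=1,2,3$. Moreover $|d_k|^2/n_k\to2m_k$ and $\ip{d_k}{y_k}/n_k\to0$. All terms are bounded in $L^2$, so in the limit
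$$m_l-m_k+(\varphi_l-\varphi_k)m_km_l=0 .$$
If one $m_k$ vanishes then all do, and we take $\gamma=\infty$. Otherwise $\gamma=1/m_k-\varphi_k$ is nonnegative and does not depend on $k$.
\end{proof}

\subsection{Uniqueness}
The next lemma is a version of the classical uniqueness theorem for semiconcave solutions of Hamilton--Jacobi equations.

\begin{lemma}\label{lem:unique}
Let $\mathcal I_1,\mathcal I_2$ be concave on $\Omega^\circ$ and equal on the diagonal. Suppose that at every point $\varphi$ where one of them is differentiable, its gradient lies on the curve $c_\varphi([0,\infty])$. Then $\mathcal I_1=\mathcal I_2$.
\end{lemma}

\begin{proof}
The coordinates of $c_\varphi$ lie in $[0,\frac12]$, so both functions are Lipschitz. The superdifferential of a concave function at an interior point is the convex hull of the limits of nearby gradients \cite[Theorem 25.6]{R}. Thus the superdifferentials at $\varphi$ meet the curve and lie in its convex hull. Put
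$$B(\varphi)=\sum_k\alpha_k\varphi_k^2+\Big(1-\sum_k\frac{\alpha_k}{\varphi_k}\Big)^{-1}.$$
For $\delta>0$ the function $\mathcal I_1-\mathcal I_2-\delta B$ attains its maximum at some $p\in\Omega^\circ$. We claim that $p$ is on the diagonal.

Suppose it is not, and let $c_p(\gamma_0)$ be a supergradient of $\mathcal I_2$ at $p$. Let $q(\gamma)$ be the mean of the $p_k$ with weights proportional to $\alpha_k(p_k+\gamma)^{-2}$, and put $q(\infty)=\sum\alpha_kp_k$. Raising $\gamma$ shifts weight to the larger $p_k$, so $q$ is nondecreasing. Let $\xi=(p_k-q(\gamma_0))_k$. The derivative of $\gamma\mapsto\ip{c_p(\gamma)}\xi$ is a positive multiple of $q(\gamma_0)-q(\gamma)$, so this function is largest at $\gamma_0$.

The one-sided derivative of a concave function in the direction $-\xi$ is the minimum of $-\ip g\xi$ over its supergradients $g$. For $\mathcal I_1$ it is therefore at least $-\ip{c_p(\gamma_0)}\xi$, and for $\mathcal I_2$ it is at most this number. On the other hand,
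$$\ip{\nabla B(p)}\xi=2\sum_k\alpha_k(p_k-q(\infty))^2+2q(\infty)\big(q(\infty)-q(\gamma_0)\big)+\beta\big(q(\gamma_0)-q(0)\big)$$
for some $\beta>0$, and this is strictly positive. So $\mathcal I_1-\mathcal I_2-\delta B$ increases in the direction $-\xi$, a contradiction.

The maximum is thus $-\delta B(p)\le0$. Letting $\delta\to0$ gives $\mathcal I_1\le\mathcal I_2$, and the hypotheses are symmetric.
\end{proof}

\begin{theorem}\label{thm:profile}
If $Y$ has profile $\varphi\in\Omega$, then $\limsup_N|I_\pi(Y)/N-J(\varphi)|\le\varepsilon(Y)$.
\end{theorem}

\begin{proof}
The expression defining $\Psi_m$ is jointly concave in $(\varphi,\gamma)$. So $\Psi_m$ is concave, and $c_\varphi(\gamma)$ is a supergradient at $\varphi$ when $\gamma$ is optimal. Hence $J$ is concave. Take a minimizing sequence of $m$ along which the optimal $\gamma$ converges in $[0,\infty]$. In the limit we get a supergradient of $J$ on the curve $c_\varphi$.

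By \eqref{eq:diag} and Lemmas~\ref{lem:R}, \ref{lem:sub} and \ref{lem:unique}, every subsequential limit $\mathcal I$ equals $J$. Proposition~\ref{prop:compare} now proves the theorem for $\varphi\in\Omega^\circ$.

If $\varphi$ is on the boundary, add the observation $\sqrt hx+w$. This changes $I_\pi/N$ by at most $h/2$ and moves the profile to $\varphi+h\in\Omega^\circ$, without increasing the excess. Let $h\to0$ and use \eqref{eq:Jlip}.
\end{proof}

\subsection{Trace ensembles}\label{sec:trace}
Let $Z$ have density proportional to $\exp(-\frac N2\Tr V(Z))$ on real symmetric matrices. We make three assumptions.
\begin{itemize}
\item[(i)] $V$ is $C^1$ and bounded below, and $V'$ has polynomial growth.
\item[(ii)] $\sup_N\E\|Z\|^q<\infty$ for every $q$.
\item[(iii)] The empirical spectral measure of $Z$ converges in probability to a probability measure $\rho$ whose Cauchy transform $G$ is bounded on the upper half-plane.
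\end{itemize}
These hold for every polynomial of positive even degree with positive leading coefficient, whether or not the support of $\rho$ is connected; see \cite{Jo}, \cite[Chapter 11]{PS} and \eqref{eq:loop} below. By (iii), $\rho$ has a bounded density and $\varphi(\lambda)=|1-\theta G(\lambda+i0)|^2$ is bounded.

In this subsection $v=x/\sqrt N$ and $Y=\theta vv^T+Z$. This is an invariant observation for the action by conjugation. Its empirical spectral measure tends to $\rho$, by interlacing. Invariance of $Z$ gives $\ip v{(z-Z)^{-1}v}\to G(z)$ in probability. By the resolvent identity, the spectral measure of $Y$ at $v$ converges in probability to the probability measure $\nu$ with Cauchy transform $G/(1-\theta G)$. Taking imaginary parts, we see that the absolutely continuous part of $\nu$ is $\rho/\varphi$. In particular $\int d\rho/\varphi\le1$ and $\log\varphi\in L^1(\rho)$.

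\begin{lemma}\label{lem:typeB}
We have $\limsup_NI_\sigma(Y)/N\le\frac12\int\log\varphi\,d\rho$.
\end{lemma}

\begin{proof}
For $x'\in\Sph$ and $v'=x'/\sqrt N$ put
\begin{equation}\label{eq:Delta}
\Delta(x')=\Tr V(Y-\theta v'v'^T)-\Tr V(Y)=-\int_0^\theta\ip{v'}{V'(Y-sv'v'^T)v'}\,ds .
\end{equation}
The posterior for the prior $\sigma$ is proportional to $e^{-N\Delta/2}\sigma$. So for any set $\mathcal T\subset\Sph$, which may depend on $(x,Y)$,
\begin{equation}\label{eq:shell}
\frac1NI_\sigma(Y)\le\frac12\E\sup_{x'\in\mathcal T}|\Delta(x')-\Delta(x)|-\frac1N\E\log\sigma(\mathcal T).
\end{equation}

Fix $\eta>0$. By (i), $|\Delta|$ is bounded by a polynomial in $\|Y\|$. By (ii), we can choose $R$ so that the event $\|Y\|>R$ contributes at most $\eta$ to the first term, for all $N$.

If $V'$ is replaced by a polynomial, the right side of \eqref{eq:Delta} becomes a fixed polynomial in the moments $\ip{v'}{Y^jv'}$. This is the type B correction, expressed through the spectral measure of $v'$. Approximating $V'$ uniformly on $[-R-\theta,R+\theta]$, we see that every small enough $\delta>0$ has the following property. Partition $\mathbb R$ into finitely many intervals $U_1,\dots,U_r$ such that those meeting $[-R,R]$ have length at most $\delta$. Put $e_k(x')=|1_{U_k}(Y)v'|^2$. Then $|\Delta(x')-\Delta(x)|\le\eta$ whenever $\|Y\|\le R$ and $\sum_k|e_k(x')-e_k(x)|\le4\delta$.

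Choose the endpoints away from the atoms of $\nu$. Let $n_k$ be the number of eigenvalues of $Y$ in $U_k$, and discard the indices with $n_k=0$. Let $\mathcal S$ be the simplex on the remaining indices, and $\bar e$ its barycenter. Take
$$\mathcal T=\{x':e(x')\in(1-2\delta)e(x)+\delta\bar e+\delta\mathcal S\}.$$
The first term of \eqref{eq:shell} is then at most $2\eta$. By \eqref{eq:dir},
$$-\frac1N\log\sigma(\mathcal T)\le\frac12\sum_k\frac{n_k}N\log\frac{n_k/N}{\max((1-2\delta)e_k(x),\delta/r)}+O\Big(\frac{\log N}N\Big).$$
The sum is a bounded continuous function of the variables $n_k/N$ and $e_k(x)$, which converge in probability to $\rho(U_k)$ and $\nu(U_k)$. Since $\nu\ge\rho/\varphi$, Jensen's inequality gives
$$\rho(U_k)\log\frac{\rho(U_k)}{\nu(U_k)}\le\int_{U_k}\log\varphi\,d\rho .$$
Thus $\limsup I_\sigma(Y)/N\le2\eta+\frac12\int\log\varphi\,d\rho-\frac12\log(1-2\delta)$. Let $\delta\to0$ and then $\eta\to0$.
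\end{proof}

\subsection{The mutual information of a spiked matrix}\label{sec:main}
We now return to the model \eqref{eq:model}.

\begin{theorem}\label{thm:main}
Let $Z$ satisfy the assumptions of \S\ref{sec:trace}. Let $\pi$ have finite moments of all orders and second moment one, and let $Y=\theta XX^T/N+Z$ with $\theta>0$. Put $\varphi=|1-\theta G(\lambda+i0)|^2$ with $\lambda\sim\rho$. Then for every $h\ge0$,
$$\lim_{N\to\infty}\frac1NI(X;Y,\sqrt hX+w)=J(\varphi+h).$$
In particular $I(X;Y)/N\to J(\varphi)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:norm} to the noise $(Z,w)$ and the norm $\|(M,a)\|=N\|M\|_1+\sqrt N|a|$, where $\|M\|_1$ is the trace norm. The gradient of the log-density is $(-\frac N2V'(Z),-w)$, whose dual norm is $O(1)$ in $L^2$. Replacing $X$ by $x$ changes the signal by $o(N)$ in $L^2$. So we may make this replacement.

Let $\mathcal P$ be a finite partition of $\mathbb R$ into intervals $U_k$ of positive $\rho$-measure, whose endpoints are not atoms of $\nu$. Let $\varphi_{\mathcal P}$ equal $\rho(U_k)/\nu(U_k)$ on $U_k$. With $P_k=1_{U_k}(Y)$ and $\alpha_k=\rho(U_k)$, the observation $Y$ has profile $\varphi_{\mathcal P}$. By Lemma~\ref{lem:typeB} its excess is at most $\frac12\|\log\varphi-\log\varphi_{\mathcal P}\|_{L^1(\rho)}$. Lemma~\ref{lem:add}, Theorem~\ref{thm:profile} and \eqref{eq:Jlip} give
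$$\limsup_N\Big|\frac1NI_\pi(Y,\sqrt hx+w)-J(\varphi+h)\Big|\le\|\log\varphi-\log\varphi_{\mathcal P}\|_{L^1(\rho)}.$$

Now let $\max_k\rho(U_k)\to0$ along a sequence of partitions. For $\rho$-almost every $\lambda$ the interval containing $\lambda$ shrinks to $\lambda$. Lebesgue's differentiation theorem then gives $\varphi_{\mathcal P}\to\varphi$ almost everywhere with respect to $\rho$. Also $\varphi_{\mathcal P}\le\sup\varphi$ and $\int d\rho/\varphi_{\mathcal P}=1$, so the functions $\log\varphi_{\mathcal P}$ are uniformly integrable. The right side therefore tends to zero.
\end{proof}

The function $h\mapsto J(\varphi+h)$ is concave. Let $m(h)$ be twice its right derivative.

\begin{corollary}\label{cor:mmse}
Let $\widehat X_h=\E[X\,|\,Y,\sqrt hX+w]$. For all but countably many $h>0$,
$$\frac1N\E|X-\widehat X_h|^2\to m(h).$$
Every estimator $\hat v(Y)$ with values in the unit sphere satisfies
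$$\limsup_N\frac1N\E\ip{\hat v}X^2\le1-m(0).$$
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:main}, \eqref{eq:immse} and concavity. For the second, let $C_h$ be the posterior covariance with side information of strength $h$. Then
$$\E\ip{\hat v}X^2\le\E|\widehat X_h|^2+\E\|C_h\|\le N-\E\Tr C_h+(\E\Tr C_h^2)^{1/2}.$$
By \eqref{eq:immse}, $\int_0^\infty\E\Tr C_h^2\,dh\le N$. Averaging over $h\in[0,h_0]$ therefore bounds the upper limit by $1-2(J(\varphi+h_0)-J(\varphi))/h_0$. Let $h_0\to0$.
\end{proof}

By Jensen's inequality the estimator $\widehat X_h/|\widehat X_h|$, which uses the side information, attains the bound $1-m(0)$ in the limit $N\to\infty$ followed by $h\to0$.

\section{Some computations: polynomial potentials and linear regression.}

\subsection{Polynomial potentials.}
For polynomial $V$ the Cauchy transform satisfies the loop equation
\begin{equation}\label{eq:loop}
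G^2-V'G+W=0,\qquad W(\lambda)=\int\frac{V'(\lambda)-V'(s)}{\lambda-s}\,d\rho(s).
\end{equation}
Where the density of $\rho$ is positive, the two roots are $G$ and $\overline G$. Hence, $\rho$-almost everywhere,
$$\varphi(\lambda)=1-\theta V'(\lambda)+\theta^2W(\lambda).$$
Thus $1-\varphi$ is the function by which the data are preprocessed in \cite{BCXM}.

\subsubsection{Gaussian noise.}
Here $\varphi=1-\theta\lambda+\theta^2$ and $R(a)=\theta^2+\theta^2a$. The expression in Lemma~\ref{lem:R} becomes
$$i(s)-\frac{sm}2+\frac{\theta^2m}2-\frac{\theta^2m^2}4 .$$
It is stationary in $m$ when $s=\theta^2(1-m)$. Its value there is $i(\theta^2(1-m))+\theta^2m^2/4$, which is the potential quoted in the introduction.

\subsubsection{Quartic noise.}
For $V=a\lambda^2/2+b\lambda^4/4$ with $b>0$, the measure $\rho$ is symmetric and
$$\varphi(\lambda)=1-\theta(a\lambda+b\lambda^3)+\theta^2\Big(a+b\lambda^2+b\int s^2d\rho(s)\Big).$$
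This family includes the main example of \cite{BCMS}. Negative $a$ is allowed, so the support may consist of two intervals.

\subsubsection{Gaussian signals.}
If $\pi$ is the standard Gaussian law, then $\kappa=0$. For any $V$ as in \S\ref{sec:trace} we get
$$\frac1NI(X;Y)\to\int\log|1-\theta G(\lambda+i0)|\,d\rho(\lambda).$$
The information is thus the integral against $\rho$ of the real part of $\log(1-\theta G)$. The imaginary part of the same function gives the correction to the spectrum found in \cite{S}.

\subsection{Linear regression.}
Let $A$ be a random matrix with $N$ columns, independent of $X$. Assume that $S=A^TA$ has an orthogonally invariant law and satisfies $\|S\|\le C$. Assume also that its empirical spectral measure converges in probability to a measure $\mu$, and let $R_\mu$ be the $R$-transform of $\mu$. The following is the formula predicted in \cite{TUK,TCVS}.

\begin{theorem}
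With $m_\mu=\int(1+s)^{-1}d\mu(s)$,
$$\frac1NI(X;A,AX+w)\to\inf_{0<m\le m_\mu}\ \sup_{s\ge0}\Big\{i(s)-\frac{sm}2+\frac12\int_0^mR_\mu(-a)\,da\Big\}.$$
\end{theorem}

\begin{proof}
The pair $(S,S^{1/2}X+w)$ carries the same information about $X$. By Lemma~\ref{lem:norm}, applied conditionally on $S$, we may replace $X$ by $x$.

Cover $[0,C]$ by disjoint intervals of length at most $\delta$ whose endpoints are not atoms of $\mu$. For the intervals of positive measure, let $P_k$ be the spectral projections of $S$ and let $t_k$ be the positive parts of the left endpoints. Since $S$ is independent of $x$, it has profile $(1,\dots,1)$ and excess $0$. Moreover,
$$\sum t_kP_k\le S\le\sum(t_k+\delta)P_k+CP_* .$$
The information is monotone in these commuting matrices. By Lemma~\ref{lem:add} and Theorem~\ref{thm:profile}, all limit points of $I/N$ lie between $J(1+t)$ and $J(1+t+\delta)$. Let $\delta\to0$ and apply \eqref{eq:Jlip} and Lemma~\ref{lem:R}.
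\end{proof}

\end{document}
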